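\documentclass[a4paper,12pt]{amsart}
\usepackage{algorithmic,amssymb,mathptmx}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\cB{{\mathcal B}}
\def\cU{{\mathcal U}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\lin}{lin}

\begin{document}

\title[Polylogarithmic bounds for regular unimodular triangulation]{Polylogarithmic bounds for the regular unimodular triangulation of polytopes and cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Knudsen, Mumford and Waterman, some multiple $cP$ of a lattice $d$-polytope $P$ has a regular unimodular triangulation. The known bound for $c$ is doubly exponential in the volume $\mu$ of $P$. We prove that one can take $c\le(\log\mu)^{d-2+o(1)}$ for fixed $d\ge3$. The same bound holds for the length of the vectors in a regular unimodular triangulation of a simplicial cone of multiplicity $\mu$, where the previous bound was polynomial. Both results are optimal up to the exponent of the logarithm (for cones if $d\ge4$), and for $3$-polytopes the true order is $(\log\mu)^{1+o(1)}$.
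\end{abstract}

\maketitle

\section{Introduction}

A unimodular triangulation of a rational cone resolves the singularities of a toric variety, and a unimodular triangulation of a dilated lattice polytope is the combinatorial core of semistable reduction \cite{KKMS}. In both cases one wants the triangulation to be \emph{regular}, that is, to consist of the domains of linearity of a convex function. Regularity makes the resulting morphisms projective. It is also needed to obtain squarefree initial ideals of toric ideals.

For a simplicial $d$-cone $C$ let $\Delta_C$ be the convex hull of $0$ and the primitive generators, and let $\mu$ be its normalized volume, the multiplicity of $C$. One asks for a small $c$ such that $C$ has a unimodular triangulation by vectors in $c\Delta_C$. Bruns and Gubeladze \cite{BG02} gave a bound exponential in $\mu$, and Bruns and von Thaden \cite{BvT} lowered it to $\mu^{O(\log\mu)}$. Von Thaden \cite{vT} reached $\mu^{O(d)}$ and pointed to the corresponding problem for polytopes, which he considered out of reach.

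For a lattice $d$-polytope $P$ of normalized volume $\mu$, the theorem of Knudsen, Mumford and Waterman \cite{KKMS} provides a $c$ such that $cP$ has a regular unimodular triangulation. The explicit bound of Haase, Paffenholz, Piechnik and Santos \cite{HPPS} is doubly exponential in $\mu$. Liu \cite{Liu} showed that all sufficiently large $c$ work. In dimension $3$, Kantor and Sarkaria \cite{KS} and Santos and Ziegler \cite{SZ} obtained unimodular triangulations for $c=4$ and for all $c\ge6$, but without a guarantee of regularity \cite[end of Section 3]{SZ}.

In this paper we prove that, for fixed $d\ge3$, both problems can be solved by regular triangulations with
$$
c=O\bigl((\log\mu)^{d-2}(\log\log\mu)^{d-1}\bigr)
$$
(Theorem \ref{main} and Corollary \ref{cones}). We also prove that a power of the logarithm cannot be avoided. Regular triangulations can require
$$
c=\Omega\Bigl(\frac{\log\mu}{\log\log\mu}\Bigr)\quad\text{and}\quad c=\Omega\Bigl(\sqrt{\frac{\log\mu}{\log\log\mu}}\,\Bigr)
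$$
for polytopes of dimension $d\ge3$ and cones of dimension $d\ge4$, respectively (Theorem \ref{lower}). This determines the exponent for $3$-polytopes. We do not determine it in the other cases.

The proof makes no use of the prime factorization of $\mu$, on which \cite{BvT,vT} rest. Its main tool is the flatness theorem, and the theorem of Knudsen, Mumford and Waterman enters only for simplices of bounded volume. Cayley polytopes, which we use throughout, are also central in \cite{HPPS,ALT,Liu}. Lemma \ref{slice} is a version of the construction by which Abramovich and Karu \cite{AK} make a toroidal morphism equidimensional. The lower bound studies the horizontal layers of empty tetrahedra, as do the constructions in \cite{KS,SZ}. For background and terminology see \cite{BG09,DRS,HPPS}.

\section{Auxiliary results}

We will measure progress by the number of independent integral linear forms that have small width on a simplex. Once there are $d$ of them, the volume is small. The flatness theorem supplies one such form for every simplex without interior lattice points. The difficulty is to find the next one without losing regularity.

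Throughout, $d\ge3$ is fixed, volumes are normalized, and $\log$ has base $2$. A quantity is \emph{bounded} if it is bounded in terms of $d$, and implied constants depend only on $d$. If the word occurs in the hypothesis and in the conclusion of a statement, the second bound may depend on the first. Such statements will be applied only a bounded number of times in succession.

Subdivisions may have rational vertices, and their maximal members are called \emph{cells}. For a polytope $Z$ we write $\lin Z$ for the vector space parallel to it, and $Z^\lambda$ for the face on which the linear form $\lambda$ is minimal. The \emph{width} of $\lambda$ on $Z$ is $\max_Z\lambda-\min_Z\lambda$.

All our subdivisions are built by the following standard operation \cite[Section 2.3]{DRS}.

\begin{lemma}\label{refine}
Let $T$ be a regular subdivision of a polytope $P$, let $A\subset P$ be a finite set containing the vertices of $T$, and let $h:A\to\RR$. For every cell $Z$ and every affine function $\ell$ with $\ell\le h$ on $A\cap Z$, form the convex hull of $\{x\in A\cap Z:\ell(x)=h(x)\}$. These polytopes constitute a regular subdivision of $P$ that refines $T$.
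\end{lemma}

We say that we \emph{refine $T$ by $(A,h)$}. Stellar subdivision is a special case, and generic heights on the vertices triangulate $T$ without new vertices. In particular, the barycentric subdivision of a regular triangulation of a $d$-polytope $P$ is regular. It comes with a \emph{colouring} $\chi:P\to\Delta^d$ onto the standard simplex. This map sends the barycentre of each $i$-face to the $i$th vertex and is an affine bijection on each cell.

Next we recall Khinchine's flatness theorem \cite[Chapter VII]{Ba}.

\begin{theorem}\label{flat}
There is an integer $w=w(d)\ge1$ with the following property. Let $\Lambda$ be a lattice in a real vector space of dimension between $1$ and $d$, and let $K$ be a compact convex set whose interior is nonempty and contains no point of $\Lambda$. Then some nonzero $u\in\Lambda^*$ has width at most $w$ on $K$.
\end{theorem}

The theorem of Knudsen, Mumford and Waterman is proved in \cite[Chapter III]{KKMS} in the following form. Let $X$ be a finite complex of lattice polytopes, glued along faces by lattice isomorphisms. Then there are an integer $c\ge1$ and a continuous function on $X$ that is convex on each polytope and whose domains of linearity there are unimodular simplices for $1/c$ times the lattice.

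\begin{corollary}\label{finite}
For every $\mu$ there is a $c=c(d,\mu)$ such that, if a $d$-polytope $P$ has a regular lattice triangulation with cells of volume at most $\mu$, then $cP$ has a regular unimodular triangulation.
\end{corollary}

\begin{proof}
Dilate by $(d+1)!$ and pass to the barycentric subdivision. The colouring identifies each simplex with a face of $\Delta^d$ that carries a lattice containing its vertices. The index of the vertex lattice is at most $(d+1)!^d\mu$. There are finitely many such pairs of a face and a lattice, and they form a finite complex $X$ that depends only on $d$ and $\mu$. Pull back the function given by the theorem for $X$, and apply Lemma \ref{refine}.
\end{proof}

We now define the structure that records our progress.

\begin{definition}
Let $\sigma$ be a simplex in $\RR^d$. A subspace $V\subset\lin\sigma$ has \emph{bounded complexity} in $\sigma$ if it is spanned by vectors $\sum n_xx$, where $x$ runs through the vertices of $\sigma$ and the $n_x$ are bounded integers with sum $0$. If $\dim\sigma=d$, we call $V$ a \emph{frame} of $\sigma$ if it has bounded complexity in $\sigma$ and $V^\perp$ is spanned by integral forms of bounded width on $\sigma$.
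\end{definition}

Here ``integral'' always refers to $\ZZ^d$, also when $\sigma$ has fractional vertices. In barycentric coordinates there are only finitely many subspaces of bounded complexity. Therefore bounded complexity is preserved when we intersect two subspaces or intersect with $\lin F$ for a face $F$. It holds for the common kernel of the linear parts of affine functions with bounded integer values at the vertices. Moreover, a frame of $\sigma$ is a frame of every $d$-simplex in $\sigma$ whose vertices have barycentric coordinates with bounded denominators.

\begin{lemma}\label{extend}
Let $V$ be a frame of $\sigma$, let $\tau\subset\sigma$ be a $d$-simplex, and let $F$ be a face of $\tau$ with $V\subset\lin F$. Let $u_1,\dots,u_s$ be linear forms on $V$ that are integral on $V\cap\ZZ^d$ and bounded on $(F-F)\cap V$. If their common kernel $V'$ has bounded complexity in $F$, then $V'$ is a frame of $\tau$.
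\end{lemma}

\begin{proof}
Barycentric coordinates show that $(\tau-\tau)\cap V\subset F-F$. So, by the Hahn--Banach theorem, $u_i$ extends to a real form $u'$ of bounded width on $\tau$. It also extends to an integral form $u''$. Write $u'-u''\in V^\perp$ in a basis of integral forms of bounded width on $\sigma$. If we round the coefficients and add the result to $u''$, we get an integral extension of $u_i$ of bounded width on $\tau$. These extensions and $V^\perp$ span $V'^\perp$.
\end{proof}

The last lemma compares sublevel sets on Minkowski sums.

\begin{lemma}\label{sublevel}
Let $X_1,\dots,X_p$ be polytopes and $\psi_i:X_i\to\RR$ continuous convex functions with minimum $0$. For $t\in\RR_{>0}^p$ and $\rho\ge0$ put
$$
K_t(\rho)=\Bigl\{\sum t_ix_i:\ x_i\in X_i,\ \sum t_i\psi_i(x_i)\le\rho\Bigr\}.
$$
If $\kappa\ge1$ and $t_i'\le\kappa t_i$ for all $i$, then $K_{t'}(\rho)$ lies in a translate of $\kappa K_t(\rho)$.
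\end{lemma}

\begin{proof}
Fix zeros $x_i^*$ of the $\psi_i$. Given $x_i\in X_i$, put $\tilde x_i=x_i^*+\frac{t_i'}{\kappa t_i}(x_i-x_i^*)\in X_i$. Then $t_i\psi_i(\tilde x_i)\le t_i'\psi_i(x_i)$ and $\sum t_i'(x_i-x_i^*)=\kappa\sum t_i(\tilde x_i-x_i^*)$.
\end{proof}

\section{The algorithm}\label{algo}

Let $F$ be a simplex whose vertices are partitioned into $m\ge1$ \emph{blocks}, each with at least two elements, and let $V$ be the direct sum of the vector spaces parallel to the blocks. We call $(F,V)$ a \emph{Cayley pair}. In this section and the next, $F$ has its vertices in a lattice $L\subset\RR^d$ and has volume at most $\nu$ with respect to $L$, where $\nu\ge4$. We put $\Lambda=L\cap V$. We want to triangulate $F$, leaving its boundary untouched, so that on each cell some nonzero form in $\Lambda^*$ is small. The algorithm deals with $m\ge2$; the case $m=1$ will be immediate.

Choose a vertex $v_j$ in the $j$th block, and let $S_j\subset V$ be the convex hull of this block, translated by $-v_j$. Let $\Delta=\conv(e_1,\dots,e_m)\subset\RR^m$. Writing $(b,y)$ for the point $\sum b_jv_j+y$, we have
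$$
F=\{(b,y):b\in\Delta,\ y\in b_1S_1+\dots+b_mS_m\}.
$$
The idea is to subdivide many fibres over $\Delta$ by convex functions that change slowly with $b$. Flatness gives a small form on one fibre, and the slow change transfers it to the neighbouring fibres. Near $e_j$ the function must be adapted to $S_j$. The passage from one $S_j$ to another is what costs a factor $\log\nu$.

Put $\gamma=1/(3d^2)$ and fix a bounded multiple $M$ of $(d!)^2$ such that $(w+1)/(M-1)\le\gamma$. Let $n$ be the least positive integer with $M^{n-1}\ge\log(\nu M^n)$, and put $D=M^n$. Then $D=O(\log\nu)$.

\subsection*{The base}
We define triangulations $\cB_0,\dots,\cB_n$ of $\Delta$. The vertices $e_j$ are called \emph{corners}, all other vertices are \emph{inner}, and a simplex is inner if all its vertices are.

Let $\cB_0$ be the trivial triangulation. Let $b_\emptyset$ be the barycentre of $\Delta$. For a nonempty proper subset $I$ of $\{1,\dots,m\}$ let $b_I$ be the barycentre of $b_\emptyset$ and the $e_j$ with $j\in I$. We obtain $\cB_1$ by stellar subdivision at $b_\emptyset$, and then at the $b_I$ in order of decreasing $|I|$. Its cells have the form
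\begin{equation}\label{chain}
\conv\bigl(\{e_j:j\in I_1\}\cup\{b_{I_1},\dots,b_{I_s}\}\bigr),\qquad I_1\subsetneq\dots\subsetneq I_s\subsetneq\{1,\dots,m\},
\end{equation}
with $s\ge1$, where $I_1$ may be empty.

For $i\ge2$ cut each inner simplex of $\cB_1$ by the hyperplanes $M^{i-1}(x_p+\dots+x_q)\in\ZZ$, where $x_1,x_2,\dots$ are its barycentric coordinates in the order of the chain. Joining the pieces with the corners gives $\cB_i$. On the inner simplices this is the standard triangulation of a dilated simplex, which is regular and unimodular; see \cite{HPPS}. It is pulled back from a single $(m-1)$-simplex by sending $b_I$ to the vertex with number $|I|$. Hence we have the following properties.
\begin{enumerate}
\item[(B1)] The inner vertices of $\cB_i$ lie in $M^{-i}\ZZ^m$, and all their coordinates are at least $3\gamma$.
\item[(B2)] $\cB_{i+1}$ is obtained by refining $\cB_i$ with heights $g_{i+1}$ that vanish at the corners and are negative at all inner vertices of $\cB_{i+1}$. The vertices of $\cB_{i+1}$ have barycentric coordinates in $M^{-1}\ZZ$ in the simplices of $\cB_i$ that contain them. For $i\ge1$, the inner ones lie in inner simplices of $\cB_i$.
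\end{enumerate}

Put $\omega_j(b_I)=0$ if $j\in I$ and $\omega_j(b_I)=1$ otherwise, and extend $\omega_j$ affinely to the inner simplices of $\cB_1$. On each of them $\omega_j$ is a partial sum $x_1+\dots+x_q$. Together with \eqref{chain} this gives:
\begin{enumerate}
\item[(B3)] Every cell $\beta$ of $\cB_n$ has an inner vertex. On the inner vertices of $\beta$, each $\omega_j$ varies by at most $M^{1-n}$. We have $\omega_j=0$ on them if $e_j\in\beta$, and there is a $j'$ such that $\omega_{j'}=1$ on them.
\end{enumerate}

\subsection*{The fibres}
Let $\eps_i=(w+1)M^{-i-1}$ and $\delta_i=\eps_0+\dots+\eps_{i-1}$, so that $\delta_0=0$ and $\delta_i\le\gamma$. Starting from $R_0=\{0\}$, define polytopes in $V$ by
$$
R_i^+=R_i+\eps_i(S_1+\dots+S_m),\qquad R_{i+1}=\conv\bigl(M^{-i-1}\Lambda\cap\operatorname{int}R_i^+\bigr).
$$
Every nonzero form in $\Lambda^*$ has width at least $\eps_i$ on $R_i^+$, so $R_{i+1}\ne\emptyset$ by Theorem \ref{flat}. To the vertices of $\cB_i$ we attach the polytopes
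$$
Q_i(e_j)=S_j,\qquad Q_i(b)=R_i+\sum_j(b_j-\delta_i)S_j\quad(b\text{ inner}).
$$
Their vertices lie in $M^{-i}\Lambda$. For a cell $\beta$ of $\cB_i$ let $Z_i(\beta)$ be the convex hull of the sets $\{b\}\times Q_i(b)$, where $b$ runs through the vertices of $\beta$. In particular, $Z_0(\Delta)=F$.

Finally, fix a Euclidean norm on $V$. For an inner vertex $b$ of $\cB_n$ put
$$
\zeta_j(b)=\gamma\,(\nu D)^{-\omega_j(b)},\qquad \eta_j(b)=b_j-\delta_n-\zeta_j(b)\in[\gamma,1].
$$
Define a convex function on $Q_n(b)$ by
$$
f_b(y)=\min\Bigl(|r|^2+\sum_j\eta_j(b)|s_j|^2\Bigr),
$$
where the minimum is taken over all representations
$$
y=r+\sum_j\eta_j(b)s_j+\sum_j\zeta_j(b)z_j,\qquad r\in R_n,\quad s_j,z_j\in S_j.
$$

\medskip
\noindent\hrulefill

\noindent\textbf{Layered triangulation -- LT}

\noindent\hrulefill
\begin{algorithmic}[1]
\REQUIRE A Cayley pair $(F,V)$ with $m\ge2$ blocks
\ENSURE A triangulation $T$ of $F$
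\STATE $T:=$ the trivial subdivision of $F$
\FOR{$i=0,\dots,n-1$}
\STATE $A':=\{(b,y): b$ an inner vertex of $\cB_{i+1}$, $y\in Q_{i+1}(b)\cap M^{-i-1}\Lambda\}$
\STATE $A:=A'\cup\{\text{vertices of }T\}$
\STATE Refine $T$ by $(A,h)$, where $h(b,y)=g_{i+1}(b)$ on $A'$ and $h=0$ elsewhere
\ENDFOR
\STATE Refine $T$ by $(A,f)$, where $f(b,y)=f_b(y)$ on $A'$ and $f=0$ elsewhere
\STATE Triangulate $T$ by generic heights on its vertices
\STATE Return $T$
\end{algorithmic}
\noindent\hrulefill
\medskip

In line 7 the sets $A$ and $A'$ are those of the last pass through the loop. The loop could have been replaced by a single pass if we only wanted small widths. We refine the base gradually in order to keep the complexity bounded as well.

\section{Bounds for layered triangulation}

The following property yields both bounds.

\begin{definition}
A subset $X\subset F$ is \emph{tame} if there are a nonzero $u\in\Lambda^*$, an affine function $a$ on $\Delta$, an $(m-1)$-simplex $\beta\subset\Delta$ and an integer $N\ge1$ such that for all $(b,y)\in X$:
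\begin{enumerate}
\item the barycentric coordinates of $b$ in $\beta$ belong to $\{0,1/M,\dots,1\}$;
\item $N(u(y)-a(b))$ is an integer of absolute value at most $w/\gamma$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{shell}
After $i$ passes through the loop, the cells of $T$ are the $Z_i(\beta)$, for the cells $\beta$ of $\cB_i$, and certain further cells, called shell cells. The points inserted in a pass lie in the relative interior of $F$ and in no earlier shell cell. The intersection of a shell cell with the set $A$ of the pass that created it is tame.
\end{lemma}

\begin{proof}
We use induction on $i$. Let $b$ be an inner vertex of $\cB_{i+1}$. By (B2), the fibre of $\bigcup_\beta Z_i(\beta)$ over $b$ is
$$
R_i+\sum_j(b_j-\delta_i)S_j=R_i^++\sum_j(b_j-\delta_{i+1})S_j,
$$
and it contains $Q_{i+1}(b)$ in its interior. The fibres depend continuously on the base point. So $A'$ lies in the relative interior of $\bigcup_\beta Z_i(\beta)$. This proves the second assertion and shows that the earlier shell cells are not changed.

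Consider a new cell in $Z_i(\beta)$, defined as in Lemma \ref{refine} by an affine function $\ell(b,y)=\ell_0(b)-\lambda(y)$. Suppose first that $\lambda=0$. The old vertices over an inner vertex $b$ have height $0>g_{i+1}(b)$ and play no role. By (B2), the cells with $\lambda=0$ are exactly the $Z_{i+1}(\beta')$ with $\beta'\subset\beta$.

Now suppose that $\lambda\ne0$; these are the new shell cells. Each vertex $(b,y)$ of the cell is either old with $y\in Q_i(b)^\lambda$, or new with $y\in Q_{i+1}(b)^\lambda$. The cap
$$
K=\{y\in R_i^+:\lambda(y)\le\min\nolimits_{R_{i+1}}\lambda\}
$$
has nonempty interior, and this interior contains no point of $M^{-i-1}\Lambda$. Hence some nonzero $u\in\Lambda^*$ has width at most $wM^{-i-1}$ on $K$. The cap contains
$$
(R_i^+)^\lambda=R_i^\lambda+\eps_i(S_1^\lambda+\dots+S_m^\lambda).
$$
If $u$ were not constant on $R_i^\lambda$, or on some $S_j^\lambda$, its width on this face would be at least $M^{-i}$, or at least $\eps_i$. Both numbers exceed $wM^{-i-1}$. So $u$ has constant values $\alpha_0\in M^{-i}\ZZ$ on $R_i^\lambda$ and $\alpha_j\in\ZZ$ on $S_j^\lambda$.

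Let $a$ be the affine function whose values at the vertices of $\beta$ are
$$
a(e_j)=\alpha_j,\qquad a(b)=\alpha_0+\sum_j(b_j-\delta_i)\alpha_j\quad(b\text{ inner}).
$$
The second formula also holds at the inner vertices of $\cB_{i+1}$ in $\beta$. This follows from (B2) if $i\ge1$, and from $\alpha_0=\delta_0=0$ if $i=0$. At an old vertex of our cell, $u(y)=a(b)$. At a new vertex,
$$
u(y)-a(b)=u(r)-\Bigl(\alpha_0+\eps_i\sum_j\alpha_j\Bigr)\qquad\text{for some }r\in R_{i+1}^\lambda.
$$
This is the difference of two values of $u$ on $K$. Thus $|u(y)-a(b)|\le wM^{-i-1}$ on the whole cell. At the points of $A$ in the cell, $u(y)$ and $a(b)$ both lie in $M^{-i-1}\ZZ$. So condition (2) holds with $N=M^{i+1}$, and condition (1) follows from (B2).
\end{proof}

\begin{lemma}\label{core}
Line 7 subdivides each $Z_n(\beta)$ into cells with tame vertex sets.
\end{lemma}

\begin{proof}
Consider a cell defined by $\ell(b,y)=\ell_0(b)-\lambda(y)$. Its vertices over a corner $e_j$ lie in $S_j^\lambda$. Its vertices over an inner vertex $b$ minimize $f_b+\lambda$ on $Q_n(b)\cap D^{-1}\Lambda$. Let $\rho_b\ge0$ be the amount by which this minimum exceeds the minimum over all of $Q_n(b)$.

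We apply Lemma \ref{sublevel} to the following polytopes, functions and coefficients, subtracting from each function its minimum:
$$
(R_n,\ |x|^2+\lambda,\ 1),\qquad(S_j,\ |x|^2+\lambda,\ \eta_j(b)),\qquad(S_j,\ \lambda,\ \zeta_j(b)).
$$
The resulting set $K_b(\rho)$ consists of the points of $Q_n(b)$ at which $f_b+\lambda$ exceeds its minimum by at most $\rho$. For inner vertices $b,b'$ of $\beta$ we have $\eta_j(b')\le\gamma^{-1}\eta_j(b)$. By (B3) and the choice of $n$,
$$
\zeta_j(b')/\zeta_j(b)\le(\nu D)^{M^{1-n}}\le2.
$$
Choose $b$ with $\rho_b$ maximal and put $K=K_b(\rho_b)$. Then $K_{b'}(\rho_{b'})$ lies in a translate of $\gamma^{-1}K$ for every inner vertex $b'$ of $\beta$. If $e_j\in\beta$, then $\zeta_j(b)=\gamma$ by (B3), so $K$ contains a translate of $\gamma S_j^\lambda$. In summary, the vertices of our cell over any one vertex of $\beta$ lie in a translate of $\gamma^{-1}K$.

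We claim that some nonzero $u\in\Lambda^*$ has width at most $w/D$ on $K$. If $\rho_b>0$, then $K$ has nonempty interior, and by convexity the excess of $f_b+\lambda$ is less than $\rho_b$ there. So the interior contains no point of $D^{-1}\Lambda$, and Theorem \ref{flat} applies. If $\rho_b=0$, then $K$ is a translate of $\sum\zeta_j(b)S_j^\lambda$, since $|x|^2$ is strictly convex. The edges of the $S_j$ generate a sublattice of $\Lambda$ of index at most $\nu$. Take $j'$ as in (B3). This index times a barycentric coordinate of the $j'$th block gives a nonzero $u\in\Lambda^*$ that vanishes on $S_j$ for $j\ne j'$ and has width at most $\nu$ on $S_{j'}$. Its width on $K$ is at most $\nu\zeta_{j'}(b)=\gamma/D$. This proves the claim.

Over each vertex of $\beta$ choose one vertex of our cell, and let $a$ interpolate the values of $u$ at these points. Then conditions (1) and (2) hold with $N=D$.
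\end{proof}

\begin{theorem}\label{cayley}
Let $(F,V)$ be a Cayley pair as in Section \ref{algo}, with $m\ge1$. Successive refinements, which insert only points of $D^{-1}L$ in the relative interior of $F$, produce a triangulation of $F$ with the following property. For each cell $\tau$ there is a nonzero $u\in\Lambda^*$ that is bounded on $(\tau-\tau)\cap V$ and whose kernel in $V$ has bounded complexity in $\tau$. If $m=1$, only points of $L$ are inserted.
\end{theorem}

\begin{proof}
If $m=1$, perform stellar subdivisions at all points of $L$ in the relative interior of $F$. The resulting cells have no interior lattice points, and Theorem \ref{flat} gives $u$.

If $m\ge2$, run the LT algorithm. By Lemmas \ref{shell} and \ref{core}, the vertex set of every cell $\tau$ of the output is tame. Since $a(b)$ is constant along $V$, we have $|u|\le2w/\gamma$ on $(\tau-\tau)\cap V$. The kernel of $u$ in $V$ is the common kernel of the linear parts of $N(u-a)$ and of $M$ times the barycentric coordinates of $\beta$. All these functions have bounded integer values at the vertices of $\tau$.
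\end{proof}

\section{Bounds for unimodular triangulation}

To apply Theorem \ref{cayley} we have to turn frames into Cayley pairs. This does subdivide the boundaries of cells, and the colouring keeps the subdivisions compatible.

\begin{lemma}\label{slice}
Let $T$ be a regular triangulation of $P$ that refines a barycentric subdivision with colouring $\chi$. Let $\theta\ne0$ be a subspace of bounded complexity in $\Delta^d$. Let $\cU$ be a set of cells of $T$ whose vertices have images under $\chi$ with bounded denominators. Then $T$ can be refined to a regular triangulation such that:
\begin{enumerate}
\item every new vertex lies in a cell of $\cU$ and has barycentric coordinates with bounded denominators in it;
\item if a new cell $\sigma$ lies in a cell of $\cU$, and $V$ is the subspace that corresponds to $\theta$ under $\chi|_\sigma$, then $(F,V)$ is a Cayley pair for a face $F$ of $\sigma$.
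\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi$ be the projection of $\Delta^d$ along $\theta$, and let $\varphi=\pi\circ\chi$. The denominator bound allows only finitely many simplices in $\Delta^d$. Choose a rational regular triangulation $\cB$ of $\pi(\Delta^d)$, given by a convex function $g$, in which the image of each of them is a union of simplices. For this it suffices to triangulate a suitable hyperplane arrangement. The choice depends only on $\theta$ and the denominator bound.

A cell $Z\in\cU$ is subdivided by the polytopes $Z\cap\varphi^{-1}(\beta)$, $\beta\in\cB$. Let $x$ be a vertex of one of them. Let $G$ be the smallest face of $Z$ containing $x$, and $\beta'$ the smallest simplex of $\cB$ containing $\varphi(x)$. Then $G\cap\varphi^{-1}(\beta')=\{x\}$. On the other hand $\beta'\subset\varphi(G)$, because $\varphi(G)$ is a union of simplices of $\cB$. So $\varphi(x)$ is a vertex of $\cB$.

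Let $A$ consist of all these points $x$ and the vertices of $T$. Refine by $(A,g\circ\varphi)$, and triangulate without new vertices. Assertion (1) holds because only finitely many configurations in $\Delta^d$ occur. In (2), the vertices of $\sigma$ are mapped to the vertices of one simplex of $\cB$. Group them according to their images. Then $V$ is the direct sum of the spaces parallel to the groups, and the groups with at least two elements span $F$.
\end{proof}

\begin{lemma}\label{stage}
Let $1\le k\le d$ and $\mu\ge4$. Let $T$ be a regular triangulation of a $d$-polytope $P$ with vertices in $c^{-1}\ZZ^d$, all of whose cells have volume at most $\mu$ and frames of dimension at most $k$. Then $T$ can be refined to a regular triangulation with vertices in $(cc')^{-1}\ZZ^d$ whose cells have frames of dimension at most $k-1$. Here $c'=O(\log(c\mu))$, and $c'$ is bounded if $k=1$ or $k=d$.
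\end{lemma}

\begin{proof}
Pass to the barycentric subdivision, whose cells inherit frames, and let $\chi$ be its colouring. We keep one chosen frame for each cell. Call a cell \emph{active} if its frame has dimension $k$, and call the image of this frame under $\chi$ its \emph{type}. The number of types is bounded. We eliminate them one after another, and we maintain the condition that the vertices of active cells have images under $\chi$ with bounded denominators.

To eliminate the type $\theta$, first apply Lemma \ref{slice} to the active cells of this type. By (1), all cells of the refinement, including those outside $\cU$, inherit frames, and the condition is maintained. Now every active cell $\sigma$ of type $\theta$, with frame $V$, determines a Cayley pair $(F,V)$. We distinguish two cases, and we decide which one holds for each pair before changing any frame.

(a) \emph{Some cell $\sigma'\supset F$ has a frame $V'\ne V$.} Since $\dim V'\le k$, the space $V\cap V'$ is smaller than $V$. It has bounded complexity in $F$. It is cut out of $V$ by integral forms of bounded width on $\sigma'$, and hence on $F$. By Lemma \ref{extend} we may replace the frame of $\sigma$ by $V\cap V'$.

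(b) \emph{All cells containing $F$ have the frame $V$.} In each of these cells, $F$ is the smallest face with $V\subset\lin F$. Therefore none of them is affected by (a), and no cell contains the faces of two different pairs of kind (b). Apply the refinements of Theorem \ref{cayley} for $F$ to the whole triangulation, giving height $0$ to the vertices outside $F$. The lattice $L\supset\ZZ^d$ is specified below. Only relative interior points of $F$ are inserted. So a cell $\conv(F\cup G)$, where $G$ is the face opposite to $F$, is replaced by the cells $\conv(\tau\cup G)$, and cells that do not contain $F$ remain unchanged. By Lemma \ref{extend}, each new cell has the frame $\ker u\subset V$ of dimension $k-1$.

After this no active cell of type $\theta$ is left. Neither (a) nor (b) creates active cells, and slicing preserves types, so we can go on to the next type.

It remains to control the denominators. The number of steps is bounded, and Lemma \ref{slice} inserts points only in active cells. Hence there is a bounded integer $c_0$ such that $L=(cc_0)^{-1}\ZZ^d$ contains the vertices of the barycentric subdivision, the vertices of all active cells, and all points inserted by slicing. In every application of (b) we use this same lattice $L$ and $\nu=(cc_0)^d\mu$. Then $D$ is the same each time, and we can take $c'=c_0D$. If $k=1$ or $k=d$, the inequalities $m\le k$ and $k+m\le d+1$ force $m=1$, and we can take $c'=c_0$.
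\end{proof}

\begin{theorem}\label{reduce}
Let $\mu\ge4$, and let the $d$-polytope $P$ have a regular lattice triangulation with cells of volume at most $\mu$. Then, for some integer $c=O((\log\mu)^{d-2})$, the polytope $cP$ has a regular lattice triangulation with cells of volume $O(c^d)$.
\end{theorem}

\begin{proof}
The space $\RR^d$ is a frame of every cell. Apply Lemma \ref{stage} for $k=d,d-1,\dots,1$. Two of these steps cost a bounded factor, and each of the other $d-2$ costs a factor $O(\log\mu)$. At the end every cell has the frame $0$. So $d$ independent integral forms have bounded width on it, and its volume is bounded. Now dilate by $c$.
\end{proof}

Iterating this theorem gives our main result.

\begin{theorem}\label{main}
Let $d\ge3$ and $\mu\ge4$. Let $P$ be a lattice $d$-polytope of volume at most $\mu$ or, more generally, one that has a regular lattice triangulation with cells of volume at most $\mu$. Then $cP$ has a regular unimodular triangulation for some positive integer
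$$
c=O\bigl((\log\mu)^{d-2}(\log\log\mu)^{d-1}\bigr).
$$
\end{theorem}

\begin{proof}
Let $\kappa(\mu)$ be the supremum, over all $P$ satisfying the more general hypothesis, of the least admissible $c$. It is nondecreasing, and it is finite by Corollary \ref{finite}. Theorem \ref{reduce} gives a bounded $c_1\ge4$ with
\begin{equation}\label{rec}
\kappa(\mu)\le c_1(\log\mu)^{d-2}\kappa(\mu'),\qquad\mu'=c_1(\log\mu)^{d(d-2)}.
\end{equation}
Choose a bounded $\mu_0\ge4$ such that $\mu'\le\mu/2$ and $c_1(\log\mu')^{d-1}\le\log\mu$ for all $\mu\ge\mu_0$. By induction, \eqref{rec} yields $\kappa(\mu)\le\kappa(\mu_0)(\log\mu)^{d-1}$ for all $\mu\ge4$. Inserting this estimate for $\kappa(\mu')$ in \eqref{rec} finishes the proof.
\end{proof}

\begin{corollary}\label{cones}
Let $d\ge3$ and $\mu\ge4$. Every simplicial $d$-cone $C$ of multiplicity at most $\mu$ has a regular unimodular triangulation $C=C_1\cup\dots\cup C_t$ such that for all $i$
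$$
\Hilb(C_i)\subset c\Delta_C,\qquad c=O\bigl((\log\mu)^{d-2}(\log\log\mu)^{d-1}\bigr).
$$
Thus the affine toric variety of $C$ has a projective resolution whose exceptional divisors have log discrepancy at most $c$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to $\Delta_C$, and take the cones over the cells of $c\Delta_C$ that contain $0$. The germ at $0$ of the convex function shows that this triangulation of $C$ is regular. The log discrepancy of the divisor of a primitive vector $v$ is the least $a$ with $v\in a\Delta_C$.
\end{proof}

\section{Lower bounds}

Let $p<q$ be consecutive Fibonacci numbers and $\Lambda=\ZZ^2+\ZZ\,(1/q,p/q)$. We equip $\RR^4$ with the lattice $\Lambda\times\ZZ^2$ and consider
$$
C_q=\{(x,y,s,t):0\le x\le s,\ 0\le y\le t\},\qquad P_q=C_q\cap\{s+t=1\}.
$$
The simplicial cone $C_q$ has multiplicity $q$, and $P_q$ is a lattice tetrahedron of volume $q$.

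\begin{lemma}\label{fib}
Let $(x,y)\in\Lambda$. If $xy=0$, then $x$ and $y$ are integers. Otherwise $|xy|\ge1/(4q)$.
\end{lemma}

\begin{proof}
Write $(x,y)=(k/q,m/q)$ with $m=kp-lq$. The first assertion follows from $\gcd(p,q)=1$. Since $p^2+pq-q^2=\pm1$, we have
$$
q^2(l^2+lk-k^2)=\pm k^2-km(2p+q)+m^2.
$$
For $k\ne0$ the left side is nonzero, so $q^2\le k^2+m^2+3q|km|$. This is impossible if $0<|km|<q/4$.
\end{proof}

Let $c$ be a positive integer. We fix a regular triangulation of $C_q$ in which every maximal cone is spanned by lattice vectors with $s+t\le c$ whose determinant, relative to the lattice, is at most $c$ in absolute value. Let $0=t_0<\dots<t_n=1$ be the values of $t/(s+t)$ on the rays. Let $f$ be a convex function on $P_q$ that defines the induced triangulation. We identify the slice $P_q\cap\{t=t_i\}$ with the rectangle $[0,1-t_i]\times[0,t_i]$.

For $\xi\in\RR^2$ let $\tau_i(\xi)$ be the set on which $f-\xi_1x-\xi_2y$ is minimal in this slice. The points $\xi$ for which $\tau_i(\xi)$ is not a single point form a polyhedral graph $\Gamma_i\subset\RR^2$, dual to the subdivision of the slice. It divides the plane into closed convex \emph{regions}. Each edge of $\Gamma_i$ is orthogonal to a segment that is an edge of $\tau_i(\xi)$ for all its points $\xi$. The unbounded edges are horizontal or vertical. The graph $\Gamma_0$ is a nonempty union of vertical lines, and $\Gamma_n$ is a union of horizontal lines. For $i\ge1$ no region of $\Gamma_i$ contains vertical rays in both directions, because no point of the slice lies on both its top and its bottom side.

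We will show that the graphs can turn from vertical to horizontal only slowly. Call a direction $(\xi_1,\xi_2)$, or a segment with this direction, \emph{$\eps$-steep} if $|\xi_1|\le\eps|\xi_2|$. Put $H=2c^5$, and assume in the next two lemmas that $q>16H^2$ and $1/q\le\eps\le1$.

\begin{lemma}\label{cross}
An edge of $\Gamma_{i+1}$ that meets an $\eps$-steep edge of $\Gamma_i$ is $64H^2\eps$-steep.
\end{lemma}

\begin{proof}
Let $\xi$ be a common point. The minimum of $f-\xi_1x-\xi_2y$ over the slice at height $t$ is a convex function of $t$, and it is affine on $[t_i,t_{i+1}]$. Subtracting this affine function, we see that $\tau_i(\xi)$ and $\tau_{i+1}(\xi)$ are slices of one simplex of the triangulation. Let $v_1,\dots,v_4$ be the given generators of a maximal cone containing it, numbered so that the $(s,t)$-parts of $v_1,v_2$ are independent.

An edge of a slice comes from two or three of the $v_j$. By Cramer's rule it is parallel to a nonzero vector $\sum n_jv_j\in\Lambda\times\{0\}$ with integers $|n_j|\le c^2$. Let $v=(x,y)$ and $v'=(x',y')$ be such vectors for our two edges, so that $|y|\le\eps|x|$. Then
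$$
q\,|xy'-x'y|\le|\det(v,v',v_1,v_2)|\le2c^4\cdot c=H.
$$
Lemma \ref{fib} and $\eps\ge1/q$ give $x^2\ge1/(4q\eps)$. Hence $|y'|\le\eps|x'|+2H\sqrt{\eps/q}$. If $|y'|\le2\eps|x'|$, we are done. Otherwise $0<|y'|\le4H\sqrt{\eps/q}<1$. Then Lemma \ref{fib} shows that $x'\ne0$ and $|y'|/|x'|\le4qy'^2\le64H^2\eps$.
\end{proof}

A path of steep edges in $\Gamma_i$ need not give rise to such a path in $\Gamma_{i+1}$. We therefore allow paths to leave the graph while they move downwards.

\begin{definition}
An \emph{$\eps$-wall} of $\Gamma_i$ is a polygonal path with finitely many segments that begins with a vertical ray coming from below, ends with a vertical ray going up, and satisfies:
\begin{enumerate}
\item[(W1)] every segment that is traversed upwards lies in an edge of $\Gamma_i$;
\item[(W2)] the horizontal extent of every bounded subpath is at most $\eps$ times its vertical extent.
\end{enumerate}
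\end{definition}

By (W2), all segments of an $\eps$-wall are $\eps$-steep.

\begin{lemma}\label{wall}
If $i<n$ and $\Gamma_i$ has an $\eps$-wall, then $\Gamma_{i+1}$ has a $2^{14}H^2\eps$-wall.
\end{lemma}

\begin{proof}
Put $\eps'=64H^2\eps$. Disjoint edges have positive distance, so Lemma \ref{cross} remains true after a small translation of $\Gamma_{i+1}$. We may therefore assume that the wall meets $\Gamma_{i+1}$ only in finitely many transversal crossings of edges. Every edge that is crossed upwards is $\eps'$-steep. There is at least one crossing, because no region contains both end rays. The crossings cut the wall into pieces, each contained in a region. We replace each piece by a new one with the same endpoints.

Consider a bounded piece from $o$ to $o'$ in a region $R$. Let $h>0$ be its vertical extent and $z$ a highest point of it. We first find a point $o_+$ of height at least $z_2-h/4$ that is reached from $o$ by going up along $8\eps'$-steep edges of $R$. If $o_2\ge z_2-h/4$, take $o_+=o$.

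Otherwise, the edge $E$ of $R$ through $o$ is $\eps'$-steep. This is known if the wall crosses $E$ upwards. If it crosses downwards, then both an $\eps$-steep downward direction and the $4\eps$-steep upward direction $z-o$ point from $o$ into $R$, which forces $E$ to be $4\eps$-steep. By symmetry assume that $R$ lies to the left of $E$. The right boundary of $R$ is the graph $\xi_1=\phi(\xi_2)$ of a concave function, with $\phi'\le\eps'$ on $[o_2,z_2]$ and $\phi(z_2)\ge z_1\ge o_1-\eps h$. For $o_2\le r\le z_2-h/4$, concavity gives
$$
\phi'(r)\ge\frac{\phi(z_2)-\phi(r)}{z_2-r}\ge-\frac{(\eps+\eps')h}{h/4}\ge-8\eps'.
$$
So we can take for $o_+$ the point of this boundary at height $z_2-h/4$.

Now rotate the plane by $180^\circ$ and reverse the path. The same argument gives a point $o_-$, at most $h/4$ above the lowest point of the piece, from which $o'$ is reached by going up along $8\eps'$-steep edges. The point $o_+$ is at least $h/2$ higher than $o_-$, and their horizontal distance is at most $17\eps'h$. The new piece runs from $o$ up to $o_+$, straight down to $o_-$, and up to $o'$. It consists of at most three monotone $34\eps'$-steep parts, and its vertical extent is at least $h/2$.

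For the last piece, which starts at a crossing $o$, the region $R$ contains the vertical ray going up from $o$. As above, the edge through $o$ is $\eps'$-steep, and we may assume that $R$ lies to its left. Now $\phi$ is concave and bounded below on $[o_2,\infty)$, so $0\le\phi'\le\eps'$ there. We follow this boundary upwards. Its last edge is unbounded and not horizontal, hence vertical. The first piece is treated symmetrically.

The new path satisfies (W1). To check (W2), take a bounded subpath of vertical extent $\tilde h$. Its intersection with any one piece has horizontal extent at most $102\eps'\tilde h$. Every piece that it contains completely replaces an old piece of vertical extent at most $2\tilde h$. So the part of the old wall between the first and the last crossing on our subpath has vertical extent at most $5\tilde h$, and these crossings have horizontal spread at most $5\eps\tilde h$. Altogether the horizontal extent is at most $209\eps'\tilde h\le2^{14}H^2\eps\tilde h$.
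\end{proof}

\begin{theorem}\label{lower}
Let $c$ be a positive integer.
\begin{enumerate}
\item If $cP_q$ has a regular unimodular triangulation, then $q<(2^{16}c^{10})^c$.
\item If $C_q$ has a regular unimodular triangulation by vectors in $c\Delta_{C_q}$, then $q<(2^{16}c^{10})^{c^2}$.
\end{enumerate}
\end{theorem}

\begin{proof}
In case (1), the cones over the cells are spanned by vectors with $s+t=c$ and determinant $\pm c$, and $n\le c$. In case (2), the determinants are $\pm1$ and $n\le c^2$. So the preceding discussion applies in both cases. Suppose that $q\ge(2^{16}c^{10})^n=(2^{14}H^2)^n$. A line of $\Gamma_0$ is a $(1/q)$-wall, and we can apply Lemma \ref{wall} $n$ times. This produces a wall of $\Gamma_n$. But $\Gamma_n$ contains no vertical ray, a contradiction.
\end{proof}

A regular unimodular triangulation restricts to one on every face. Taking iterated lattice pyramids of height one over $P_q$, and the cones $C_q\times\RR_+^{d-4}$, we obtain the lower bounds of the introduction in all higher dimensions. Since there is a Fibonacci number between $\mu/2$ and $\mu$, we can summarize the result for polytopes as follows.

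\begin{corollary}
For $d\ge3$ let $c_d(\mu)$ be the least number such that every lattice $d$-polytope $P$ of volume at most $\mu$ has a multiple $cP$, $1\le c\le c_d(\mu)$, with a regular unimodular triangulation. Then, as $\mu\to\infty$,
$$
(\log\mu)^{1-o(1)}\le c_d(\mu)\le(\log\mu)^{d-2+o(1)}.
$$
In particular, $c_3(\mu)=(\log\mu)^{1+o(1)}$.
\end{corollary}

\end{document}
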